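\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
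\newcommand{\cV}{\mathcal V}
\newcommand{\fD}{\mathfrak D}

\title{Compact moduli of plane curves over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that, for $d$ prime to $3$, Hacking's compactification of the moduli space of plane curves of degree $d$ extends to a smooth and proper algebraic stack over $\bZ$. In particular, a smooth plane curve of degree $d$ over any discretely valued field acquires a unique stable model, as a surface-divisor pair, after a finite extension. There is no restriction on the residue characteristic.
\end{abstract}

\section{Introduction}

Let $V_d$ denote the moduli stack of smooth plane curves of degree $d\ge4$. It is defined and smooth over $\bZ$. Over $\bC$, Hacking \cite{Hac} compactified it by a stack of \emph{stable pairs} $(X,D)$. Here $X$ is a degeneration of $\bP^2$, the curve $D$ is a limit of plane curves, and $(X,(\frac3d+\epsilon)D)$ is semi log canonical. He proved that this stack is smooth when $d$ is prime to $3$. The normal surfaces which occur are governed by the Markov equation \cite{Ma}, \cite{HP}, and the stack is related to the GIT quotient by wall crossings \cite{ADL}, \cite{AB}.

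All of this work is in characteristic zero. A stable limit is constructed by taking a semistable resolution and then running the minimal model program on a threefold. The second step is now available in residue characteristic $p>5$ \cite{BM}, and Arvidsson, Bernasconi and Patakfalvi \cite{ABP} have proved properness of the moduli of stable surfaces over $\bZ[1/30]$ assuming a form of the first step. For plane curves, the theory available at every prime has been geometric invariant theory \cite{Ko1}, \cite{SW}, \cite{SSW}, and its semistable models are not unique.

In this paper we construct the compactification over $\bZ$, unconditionally.

\begin{thm}\label{main}
Let $d\ge4$ be prime to $3$. The stable pairs of degree $d$ form an algebraic stack $\cM_d$ with finite diagonal which is smooth and proper over $\Spec\bZ$. The open substack $V_d$ is dense in every fibre. The locus where $X$ is not the plane is a relative normal crossing divisor. The stack $\cM_d\otimes\bC$ is Hacking's compactification.
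\end{thm}

\begin{thm}\label{reduction}
Let $d$ be as above and let $D$ be a smooth plane curve of degree $d$ over a discretely valued field. After a finite extension of valued fields, $(\bP^2,D)$ extends to a family of stable pairs over the valuation ring. The extension is unique.
\end{thm}

We also find that the Markov equation controls the normal surfaces in every characteristic (Corollary~\ref{markov}). For $d$ divisible by $3$ we obtain less: a normal model with log canonical special fibre exists (Proposition~\ref{three}), but we do not construct a proper stack. We do not address projectivity of the coarse moduli space.

The case $d=4$ already shows what to expect. The Klein quartic reduces to a double conic in a suitable model at the prime $7$. Its stable pair there is the curve $z^2=x^7y-xy^7$ on the cone $\bP(1,1,4)$; compare \cite{El}. In characteristic $2$ the same equation defines a stable pair whose automorphism group scheme is not reduced (Example~\ref{two}). So $\cM_d$ need not be Deligne--Mumford at small primes, although it remains smooth and proper.

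We outline the proof of properness. It uses birational geometry only in dimension two. We regard a model of the plane as a graded lattice in the polynomial ring. If the special fibre of a model is too singular, a divisor computing the log canonical threshold defines a filtration, and we move the lattice a short distance in that direction. This lowers a real number, the weight of the model. The idea goes back to Langton \cite{La}; see also \cite{Ko1}, \cite{AHH}, \cite{SW}. We do not show that the process terminates. We show instead, by a compactness argument for valued fields, that the weight attains its minimum. Among the resulting models we then choose a smallest lattice, and prove that it is stable. Uniqueness follows from a count of jets which is valid in mixed characteristic.

Several ingredients have familiar counterparts. The weight is that of Musta\c{t}\u{a} and Nicaise \cite{MN}. In characteristic zero, degenerations attached to log canonical places are studied in \cite{AB} and \cite{Pe}. The index bound and the outline of the deformation theory follow \cite{Hac}, and the use of jets follows \cite{EMY}.

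The paper is organised as follows. Section~\ref{pairs} contains the definitions. Section~\ref{fano} proves the vanishing theorems for surfaces which replace Kodaira vanishing, and Section~\ref{jets} treats log canonical singularities in families. In Section~\ref{stack} we construct $\cM_d$ and prove that it is smooth. Stable models are shown to be unique in Section~\ref{unique} and to exist in Sections~\ref{modify} and~\ref{exist}. Section~\ref{examples} gives an example and the result for $d$ divisible by $3$.

\section{Stable pairs}\label{pairs}

We define stable pairs over an arbitrary base. We work with graded rings, because canonical coverings may be inseparable.

\begin{notn}
Throughout, $k$ is an algebraically closed field of any characteristic. We fix $d\ge4$ prime to $3$, put $c=3/d$, and fix integers $\alpha,\beta$ with $\alpha d+3\beta=1$. We use the abbreviations lc, slc, plt and klt as in \cite{Ko2}. An \emph{lc place} is a divisor of log discrepancy zero. A \emph{T-singularity} is a toric singularity $\frac1{en^2}(1,ena-1)$ with $(a,n)=1$. It is a \emph{Wahl singularity} of index $n$ if $e=1$.
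\end{notn}

We use the following facts about surfaces, which hold in all characteristics.
\begin{enumerate}
\item[(S1)] A singularity resolved by a chain of smooth rational curves is \'etale locally toric, compatibly with curves meeting the ends of the chain transversally \cite[\S2]{LN}. If $(Y,E)$ is lc and $E$ is a unibranch curve, then a singular point of $Y$ on $E$ is either cyclic or dihedral \cite[\S3.3]{Ko2}. In the dihedral case some exceptional curve meets two $(-2)$-curves which are ends of the graph. In the cyclic case the pair is plt and toric. The local class group then has some order $r$ and is generated by $K_Y+E$, and the different has coefficient $1-1/r$. For $(Y,E)$ plt and a Weil divisor $M$, the toric description gives an exact sequence
\begin{equation}\label{restrict}
0\to\cO_Y(M-E)\to\cO_Y(M)\to\cO_E(\lfloor M|_E\rfloor)\to0 .
\end{equation}
\item[(S2)] The minimal model program holds for $\bQ$-factorial surfaces with a boundary, and inversion of adjunction holds for surfaces \cite{Ta}.
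\item[(S3)] A projective rational surface with T-singularities satisfies
$$K^2+\rho+\sum(e-1)=10.$$
This is Noether's formula on the minimal resolution; see \cite[Proposition~2.6]{HP}.
\end{enumerate}

\begin{defn}\label{plane}
A \emph{degenerate plane} over $k$ is a finitely generated graded $k$-algebra $R$ such that $X=\Proj R$ has the following properties.
\begin{enumerate}
\item We have $\dim R_m=\binom{m+2}2$ for $m\ge0$. Moreover $R=\bigoplus_{m\in\bZ}H^0(\cO_X(m))$ and $\omega_X\cong\cO_X(-3)$.
\item \'Etale locally at each closed point $P$, the graded algebra $\bigoplus_{m\in\bZ}\cO_X(m)$ is
$$k[x,y,z,\sigma^{\pm1}]/(xy-\zeta)\qquad\text{or}\qquad k[x,y,z,\sigma^{\pm1}]/(xy),$$
with $P$ given by $x=y=z=0$. Here $\sigma$ has degree $r\ge1$, called the \emph{index} of $P$. The degrees of $x,y,z$ are prime to $r$, we have $\deg x=-\deg y$, and $\zeta=z^r\sigma^{-\deg z}$.
\item Either $X$ is normal and rational (\emph{type A}), or $X$ is a union of two normal rational surfaces $X_1,X_2$ meeting in a curve $\Delta\cong\bP^1$ (\emph{type B}). For type B we require that at most two points of $\Delta$ have index greater than $1$, and that $\Delta_1^2+\Delta_2^2\ge0$, where $\Delta_i$ denotes $\Delta\subset X_i$.
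\end{enumerate}
\end{defn}

We write $L$ for the divisor class of $\cO_X(1)$. Thus $3L\sim-K_X$ and $L^2=1$. The first model in (2) is a Wahl singularity of index $r$, or a smooth point if $r=1$. For type A we have $\rho(X)=1$ by (S3). For type B, Noether's formula gives
\begin{equation}\label{rho}
\Delta_1^2+\Delta_2^2=3-\rho(X_1)-\rho(X_2);
\end{equation}
the calculation in \cite[Lemma~9.3]{Hac} involves only resolution graphs.

The quasi-polynomial $\chi(\cO_X(m))$ equals $(m+1)(m+2)/2$ for large $m$, hence for all $m$. By (1) and Serre duality, $H^1(\cO_X(m))=0$ for all $m$. So $R$ is Gorenstein, and $\omega_R$ has a generator $\Omega$ of degree $3$. Comparing it with the local generator $\frac{dx}x\wedge dz\wedge\frac{d\sigma}\sigma$ shows that
\begin{equation}\label{degz}
\deg z\equiv3\pmod r .
\end{equation}

\begin{defn}
A \emph{pair of degree $d$} is a degenerate plane together with a divisor $D=(F=0)$, where $F\in R_d$ is not a zero divisor. It is \emph{semistable} if $(X,cD)$ is slc, and \emph{stable} if $(X,(c+\epsilon)D)$ is slc for some $\epsilon>0$. Unlike \cite{Hac}, we allow a semistable pair to be of type B.
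\end{defn}

\begin{defn}
A \emph{family of degenerate planes} over a scheme $S$ is a finitely presented graded $\cO_S$-algebra $\cR$, with locally free graded pieces, whose geometric fibres are degenerate planes. Let $\cN_d$ be the stack of such families together with a line subbundle of $\cR_d$ defining a stable pair in each geometric fibre. The grading gives a central subgroup $\bG_m$ of every automorphism group. We define $\cM_d$ to be the rigidification of $\cN_d$ along this subgroup.
\end{defn}

\begin{rem}\label{compare}
Over $\bC$ this is Hacking's stack. Indeed, his stable surfaces have the singularities and components described in (2) and (3), by \cite[6.2, 7.1, 9.1 and 9.3]{Hac}. The class $L=\alpha D-\beta K_X$ satisfies $3L\sim-K_X$ and $dL\sim D$. In a $\bQ$-Gorenstein family it is a line bundle on the canonical covering stack. Kodaira vanishing for slc surfaces shows that its section ring commutes with base change, and a smoothing gives the Hilbert function in (1). Conversely $r$ is prime to $3$ by (\ref{degz}), so the slice $\sigma=1$ in (2) is the canonical covering. Thus our families are $\bQ$-Gorenstein. They are smoothable by Theorem~\ref{smooth}.
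\end{rem}

We will use the hypothesis on $d$ repeatedly in the following form.

\begin{lem}\label{prime}
Let $(Y,E)$ be a plt surface pair and $G$ an effective Weil divisor such that $(Y,E+cG)$ is lc. Then all coefficients of $cG$ and of $\Diff_E(cG)$ are less than $1$. In particular $(Y,E+cG)$ is plt near $E$.
\end{lem}
\begin{proof}
Each coefficient is at most $1$ and has the form $1-(1-ci)/r$ with $i,r$ integers. Since $3\nmid d$, we have $ci\ne1$.
\end{proof}

\section{Preliminary results on surfaces}\label{fano}

We introduce a class of pairs on which the vanishing theorems we need hold in every characteristic. We show that it contains all the pairs which arise from degenerate planes.

\begin{defn}\label{adm}
Let $Y$ be a normal projective rational surface with $\rho(Y)\le2$, and let $E\cong\bP^1$ be a curve with $(Y,E)$ plt. Suppose that $Y$ has at most two singular points on $E$ and only Wahl singularities elsewhere. We call $(Y,E)$ \emph{admissible} if one of the following holds.
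\begin{enumerate}
\item[(a)] The divisor $-(K_Y+E)$ is ample, and either $E^2\ge0$ or $E$ is a section of a $\bP^1$-fibration of $Y$.
\item[(b)] We have $E^2<0$, and there is a contraction $Y\to Y'$ of a curve $\Gamma\ne E$ such that the image $(Y',E')$ is admissible of kind (a).
\end{enumerate}
\end{defn}

\begin{prop}\label{admissible}
\begin{enumerate}
\item The components $(X_i,\Delta_i)$ of a degenerate plane of type B are admissible.
\item Let $X$ be of type A and let $B\equiv bL$ be an effective $\bQ$-divisor such that $(X,B)$ is lc but not klt. Suppose that $b<3$, or that $B=cD$ for a pair $(X,D)$ of degree $d$. Then there is an lc place $E$ such that $(Y,E)$ is admissible, where either $Y=X$ or $Y\to X$ is the extraction of $E$. If $B=cD$, then $E$ is exceptional and $-(K_Y+E)$ is big.
\end{enumerate}
\end{prop}

We first prove two lemmas.

\begin{lem}\label{twopoints}
Let $Y$ be a projective rational surface of Picard number $1$. Let $E$ be a curve such that $(Y,E)$ is plt and $-(K_Y+E)$ is ample, and suppose that the singularities of $Y\setminus E$ are Wahl. Then $(Y,E)$ is admissible.
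\end{lem}
\begin{proof}
By adjunction $E\cong\bP^1$, and $E$ contains at most three singular points. Suppose there are three. Their orders $r_i$ are $(2,2,r)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, and
$$-(K_Y+E)\cdot E=\sum1/r_i-1=1/l,$$
where $l=r,6,12,30$ respectively. Any sum $\sum a_i/r_i$ with $(a_i,r_i)=1$ lies in $\frac1l\bZ$.

Resolve the three points minimally. Let $\tilde Y$ be the resulting surface and $G$ the reduced inverse image of $E$. Let $r_i/a_i$ be the continued fractions of the three chains, read starting from $E$, and let $r_i/a_i'$ be those of the reversed chains. Then
$$E^2\equiv\sum a_i/r_i\pmod{\bZ},\qquad (K_{\tilde Y}+G)^2=(K_Y+E)^2-\sum a_i'/r_i .$$
The first formula gives $E^2=h/l$ for a positive integer $h$. Since $\rho(Y)=1$, we get $(K_Y+E)^2=1/(hl)$. The number $(K_{\tilde Y}+G)^2$ is an integer by (S3), so the second formula forces $h=1$.

Hence $K_Y\equiv-2E$ and $\sum(a_i-1)/r_i\in\bZ$. In each of the four cases this implies that every $a_i=1$. So $\rho(\tilde Y)=4$ and
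$$K_{\tilde Y}^2=\frac4l-\sum\frac{(r_i-2)^2}{r_i}=8-\sum r_i\le2 .$$
But (S3) gives $K_{\tilde Y}^2=6$, a contradiction.
\end{proof}

\begin{lem}\label{extract}
Let $P\in X$ be a smooth or Wahl point, of index $n$. Let $(X,B)$ be lc with $B\ge0$, and let $\pi\colon Y\to X$ extract an lc place $E$ with centre $P$. Then $(Y,E)$ is plt along $E\cong\bP^1$, with at most two singular points on $E$. If $r_1,r_2\ge1$ are their orders, then
$$E^2=-\frac{n^2}{r_1r_2},\qquad K_Y+E=\pi^*K_X+\frac{r_1+r_2}{n^2}E .$$
\end{lem}
\begin{proof}
The pair $(Y,E)$ is lc. On the minimal resolution of $Y$ the curves over $P$ form a normal crossing tree of smooth rational curves, in which only $E$ can be a $(-1)$-curve. If it is, it meets at most two other curves. If it is not, the tree is the chain resolving $P$. So there are at most two singular points on $E$.

Suppose one is dihedral, with a curve $C$ meeting two terminal $(-2)$-curves. Contract $(-1)$-curves until the minimal resolution of $P$ is reached. The curve $C$ never becomes a $(-1)$-curve, because the chain $[2,1,2]$ is not negative definite. So both ends of the chain resolving $P$ are $(-2)$-curves. This does not happen for a Wahl singularity.

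Thus $(Y,E)$ is plt and the tree is a chain. Its determinant is $n^2=-r_1r_2E^2$. The last formula follows from $(K_Y+E)\cdot E=-1/r_1-1/r_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{admissible}]
Consider (2). If there is no exceptional lc place, then $(X,B)$ is plt and $B$ has a component $E$ of coefficient $1$. In this case $B$ is not of the form $cD$, so $b<3$ and Lemma~\ref{twopoints} applies.

Otherwise let $\pi\colon Y\to X$ extract any exceptional lc place $E$, and let $B_Y$ be the strict transform of $B$. By Lemma~\ref{extract},
\begin{equation}\label{volume}
(K_Y+E)^2=9-\frac{(r_1+r_2)^2}{n^2r_1r_2}.
\end{equation}
This is nonzero, since $x+1/x=9n^2-2$ has no rational solution.

There is a boundary $\Theta$ not containing $E$ such that
$$K_Y+E+\Theta\equiv0,\qquad\lfloor\Diff_E\Theta\rfloor=0 .$$
If $B=cD$, take $\Theta=B_Y$ and use Lemma~\ref{prime}. If $b<3$, the class $\epsilon B_Y+(3-b)\pi^*L$ is ample for small $\epsilon>0$, because $B_Y\cdot E>0$. Take $\Theta$ to be $(1-\epsilon)B_Y$ plus a general representative of this class with small coefficients.

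The cone of curves of $Y$ has two rays, and $E$ spans one. The divisor $E$ is positive on the other, so that ray is $(K_Y+\Theta)$-negative and can be contracted.

Suppose the contraction is a fibration, with general fibre $f\cong\bP^1$. Then $(K_Y+E)\cdot f\le0$, and equality would give $(K_Y+E)^2=0$. So $-(K_Y+E)$ is ample and $E\cdot f=1$. This is case (a).

Suppose it is birational, contracting $\Gamma$ to a point of $E'\subset Y'$. It is crepant for $K_Y+E+\Theta$, so the different is unchanged and $(Y',E'+\Theta')$ is plt near $E'$. We claim that $\Theta'\ne0$. Otherwise $K_{Y'}+E'\equiv0$. As at most one singular point on $E'$ is new, there are exactly three, of orders $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and $r_1,r_2$ are two of these orders. Then (\ref{volume}) is positive. But $-(K_Y+E)\equiv\Theta$ is supported on $\Gamma$, a contradiction. So $-(K_{Y'}+E')$ is ample, and Lemma~\ref{twopoints} puts us in case (b). Write the pullback of $K_{Y'}+E'$ as $K_Y+E+\theta\Gamma$. If $\theta<0$ then $-(K_Y+E)$ is ample, and if $\theta\ge0$ it is big. This proves (2).

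For (1), the divisor $-(K_{X_i}+\Delta_i)$ is ample, and $\rho(X_i)\le2$ by (\ref{rho}). If $\Delta_i^2<0$, apply the preceding argument with $\Theta$ a general representative of this ample class.
\end{proof}

\begin{prop}\label{vanishing}
Let $(Y,E)$ be admissible.
\begin{enumerate}
\item If $M$ is a nef Weil divisor then $H^1(\cO_Y(M-E))=0$.
\item The reflexive hull of $\Omega^1_Y(\log E)\otimes\cO_Y(K_Y+E)$ has no nonzero section.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Either $-(K_Y+E)$ is ample, or we are in case (b) and $K_{Y'}+E'$ pulls back to $K_Y+E+\theta\Gamma$ with $\theta\ge0$. In characteristic zero the assertion is then Kawamata--Viehweg vanishing.

In characteristic $p$ we extend a Frobenius splitting from $E$, as in \cite[\S2.2]{CTW}. Let $\phi$ be the $q$-th power Frobenius, where $q$ is a power of $p$. We claim that for any effective divisor $A$ not containing $E$, the map
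\begin{equation}\label{split}
\cO_Y\to\phi_*\cO_Y((q-1)E+A)
\end{equation}
splits when $q$ is large.

Suppose first that $-(K_Y+E)$ is ample. Put $G=(1-q)(K_Y+E)-A$. We need a section of $\cO_Y(G)$ whose image under the trace $\phi_*\cO_Y(G)\to\cO_Y$ is a nonzero constant. By (\ref{restrict}) the trace induces a map $\phi_*\cO_E(\lfloor G|_E\rfloor)\to\cO_E$. This is the trace of $E$, as one checks at the generic point. Choose a coordinate $z$ on $E$ so that the different is supported in $\{0,\infty\}$. Choose a polynomial $g$ with $g(0)=1$ whose divisor is at least $A|_E$ away from $0$ and $\infty$. The different has coefficients less than $1$, so for large $q$ the form $g\cdot(dz/z)^{1-q}$ is a section of $\lfloor G|_E\rfloor$ with trace $1$. It lifts to $Y$ by Serre vanishing.

In the remaining case, apply this to $Y'$ and a divisor not containing $E'$ whose pullback is at least $A$. Since $\theta\ge0$, the resulting splitting also splits (\ref{split}). This proves the claim.

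Twisting (\ref{split}) by $M-E$ and taking reflexive hulls, we see that $H^1(\cO_Y(M-E))$ injects into $H^1(\cO_Y(qM-E+A))$. Some multiple of $M$ is nef and Cartier. So by Fujita's vanishing theorem \cite{Fu}, applied to finitely many sheaves, the latter group vanishes for all $q$ if $A$ is sufficiently ample.

(2) A section on $Y$ gives one on $Y'$, so we may assume (a). If $E$ is a section of a fibration, the sheaf restricts on a general fibre to an extension of $\cO(-2)$ by $\cO(-1)$, and we are done. Suppose $E^2\ge0$. Let a nonzero section vanish to order exactly $j$ along $E$, and put $G=K_Y+E-jE$. Then $G\cdot E<0$. In a toric chart the section is a combination of logarithmic differentials of characters with coefficients in $\cO_Y(G)$. Its residue along $E$ is therefore a section of $\cO_E(\lfloor G|_E\rfloor)$, and so vanishes. Its restriction to $E$ is then a nonzero section of $\Omega^1_E(0+\infty)\otimes\cO_E(\lfloor G|_E\rfloor)$. This sheaf also has negative degree, a contradiction.
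\end{proof}

\section{Log canonical singularities in families}\label{jets}

The punctured cone $U=\Spec R\setminus\{0\}$ of a degenerate plane has hypersurface singularities. This allows us to study the slc condition by means of jets.

Let $(X,D)$ be a pair of degree $d$ and $\gamma>0$ a rational number. Near a closed point $Q$, write $U$ as $(f=0)$ in a smooth fourfold $A$, and lift $F$ to $A$. Put $h=f^NF^{\gamma N}$, where $N$ is sufficiently divisible.

\begin{lem}\label{arcs}
The pair $(X,\gamma D)$ is slc if and only if, for all $Q$ and $m$, the arcs centred at $Q$ along which $h$ has order at least $m$ have codimension at least $m/N$ in the space of arcs of $A$.
\end{lem}
\begin{proof}
Let $s$ be a rational section of $\cO_X(1)$. Locally on $X$ the form $\Omega^N/F^{\gamma N}$ is a power of $\sigma$ times $\omega\wedge(ds/s)^N$, where $\omega$ generates $\cO_X(N(K_X+\gamma D))$. So, locally over $X$, the pair $(U,\gamma(F))$ is crepant birational to the product of $(X,\gamma D)$ and $(\bP^1,0+\infty)$. A divisorial valuation centred on $X$ extends to one centred on $U$, monomial in $s$, by giving $\sigma$ the value $0$. Hence $(X,\gamma D)$ is slc if and only if $(U,\gamma(F))$ has nonnegative minimal log discrepancy at every closed point.

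We now use two theorems of Ishii and Reguera, valid in any characteristic \cite[\S3]{IR}. For a reduced hypersurface, the minimal log discrepancy of $(U,\gamma(F))$ at $Q$ equals that of $(A,(f)+\gamma(F))$; this is \cite[Theorem~3.23]{IR}, since Mather--Jacobian discrepancies of a hypersurface are those computed with its dualising sheaf. On the smooth variety $A$, this number is the infimum over $m$ of the codimension in the statement minus $m/N$.
\end{proof}

\begin{prop}\label{adjunction}
Let $O$ be a complete discrete valuation ring with uniformiser $t$ and residue field $k$. Let $\cR$ be a family of degenerate planes over $O$, with punctured cone $\cU$, and let $\Omega$ generate $\omega_{\cR/O}$. Let $F\in\cR_d$, and suppose that the special fibre $(X,\gamma D)$ is slc.

Let $\cV$ be a smooth $O$-scheme with nonempty special fibre and $\varphi\colon\cV\to\cU$ a morphism which is an open immersion on generic fibres. If $\varphi^*\Omega$ is $t^a$ times a generator of $\omega_{\cV/O}$, and $t^b$ divides $\varphi^*F$, then $a\ge\gamma b$.
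\end{prop}
\begin{proof}
It suffices to prove $a+4\ge\gamma b$, because a ramified extension of $O$ multiplies $a$ and $b$ by an arbitrary positive integer.

Shrink $\cV$ so that it maps into an open subset of $\cU$ given by $f=0$ in a smooth $O$-scheme with \'etale coordinates $x_1,\dots,x_4$. We may assume that $\varphi^*(\partial f/\partial x_1)$ is $t^e$ times a unit. Choose a closed point of the special fibre of $\cV$, with image $Q$. Identify the sets of $O$-points reducing to these two points with $(tO)^3$ and $(tO)^4$. Fix $\nu>\max(e,b)$ and define
$$\Phi\colon(tO)^4\to(tO)^4,\qquad\Phi(v,y)=\varphi(v)+(t^\nu y,0,0,0).$$
This map is given by power series. It is injective, by Hensel's lemma and the injectivity of $\varphi$. Since $\Omega$ is a unit times $dx_2\wedge dx_3\wedge dx_4/(\partial f/\partial x_1)$, the Jacobian of $\Phi$ is $t^J$ times a unit, where $J=\nu+e+a$. The function $h=f^NF^{\gamma N}$ has order at least $m=N(\nu+e+\gamma b)$ on the image of $\Phi$.

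Take $n>\max(2J,m)$. Write points of $(tO/t^nO)^4$ as $x_i=\sum_{j=1}^{n-1}[x_{ij}]t^j$, using Teichm\"uller representatives in mixed characteristic. This identifies the set with an affine space over $k$, on which $\Phi$ induces a morphism $\Phi_n$, after perfection in mixed characteristic.

The fibres of $\Phi_n$ have dimension $J$. This is the usual change of variables argument; compare \cite{Se}. If $\Phi(x')\equiv\Phi(x)$ modulo $t^n$, then Newton's lemma and injectivity give $x'=x+t^{n-J}u$. The remaining condition is $d\Phi_x(u)\equiv0$ modulo $t^J$, and its solutions modulo $t^J$ form a module of length $J$. It follows that the locus $C$ where $\ord h\ge m$ has codimension at most $J$.

Let $C_0$ be the corresponding locus for the reduction $\bar h$, with $k[[t]]$ in place of $O$. We claim that $\dim C\le\dim C_0$. Give $x_{ij}$ weight $j$, and let $B$ be the polynomial ring in the $x_{ij}$, or its perfection in mixed characteristic. Consider the series $\sum[b_j]t^j$ with $b_j\in B$ of weight at most $j$. They form a ring, and taking the weight $j$ part of each $b_j$ is a ring homomorphism to $B[[t]]$. In equal characteristic this is clear. In mixed characteristic we have
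$$[b]+[b']=[b+b']+\sum_{l\ge1}[S_l(b,b')]t^l,$$
where each $S_l$ is homogeneous of degree $1$, with exponents in $\bZ[1/p]$. So a carry from position $j$ has weight at most $j$ and lands in a later position, where it does not affect the part of top weight.

Applying the homomorphism to $h(x)$ gives $\bar h(\sum x_{ij}t^j)$. Thus each nonzero equation of $C_0$ is the leading form of an equation of $C$, which proves the claim. By Lemma~\ref{arcs} the codimension of $C_0$ is at least $m/N-4$; the $4$ accounts for fixing the centre. Hence $J\ge m/N-4$, that is, $a+4\ge\gamma b$.
\end{proof}

\section{The moduli stack of stable pairs}\label{stack}

We show that $\cM_d$ is an algebraic stack of finite type, smooth over $\bZ$. For use in the proof of properness, we establish boundedness for an arbitrary rational coefficient $\gamma>0$.

\begin{thm}\label{bounded}
There is an integer $N_0$, depending only on $d$ and $\gamma$, such that $R$ is generated in degrees at most $N_0$ whenever $(X,D)$ is a pair of degree $d$ with $(X,\gamma D)$ slc.
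\end{thm}
\begin{proof}
We first show that every index satisfies $r\le\max(d,3/\gamma)$, following \cite[Theorem~4.5]{Hac}. Suppose $r>2/\gamma$. At a Wahl point, the valuation of $U$ with values $(r,r,2,0)$ on $(x,y,z,\sigma)$ has log discrepancy $2$. Its value on $F$ is at most $2/\gamma$, so $F$ contains a monomial $z^l\sigma^j$ with $l\le1/\gamma$. At a point of $\Delta$ the same conclusion follows by adjunction to $\Delta$. By (\ref{degz}), $r$ divides $3l-d$. This is nonzero, which gives the bound.

So $NL$ is Cartier for some $N$ depending only on $d$ and $\gamma$. We show that it is base point free. Harbourne proved that on a smooth rational surface with $-K$ effective, a nef divisor $H$ with $-K\cdot H\ge2$ is base point free \cite[Theorem~III.1]{Har}. Effectivity of $-K$ passes to the minimal resolution, so this settles type A.

For type B, the maps $H^0(X_i,mL)\to H^0(\Delta,\lfloor mL|_\Delta\rfloor)$ are surjective for $m\ge0$, by Proposition~\ref{vanishing}. For $m=3$ the target is nonzero, since $\Delta$ contains at most two singular points of $X_i$. So $-K_{X_i}$ is effective. Also $-K_{X_i}\cdot NL=(3L+\Delta_i)\cdot NL$ is a sum of two positive integers. Hence $NL$ is base point free on each $X_i$, and the surjectivity allows us to extend sections to $X$.

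Thus $R$ has a system of parameters of degree $N$. Being Cohen--Macaulay, it is free over the subring they generate. The Hilbert series shows that a basis lies in degrees at most $3N-3$. Take $N_0=3N$.
\end{proof}

\begin{prop}\label{hilbert}
There is a scheme $H_\gamma$ of finite type over $\bZ$ parametrising degenerate planes $R$ together with bases of $R_1,\dots,R_{N_0}$, a generator $\Omega$ of $\omega_R$, and an element $F\in R_d$ such that $(X,\gamma D)$ is slc. The stack $\cM_d$ is algebraic and of finite type over $\bZ$, with affine diagonal.
\end{prop}
\begin{proof}
Graded algebras with the given Hilbert function and generators are parametrised by a multigraded Hilbert scheme, which is projective over $\bZ$ \cite{HS}. We must show that our conditions are open. If they hold at the generic point of an integral base, they hold on a nonempty open subset, by spreading out \'etale charts and a log resolution. So it suffices to show that they pass from the special fibre to the generic fibre over a complete discrete valuation ring with residue field $k$.

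The Gorenstein condition is open, and it gives Definition~\ref{plane}(1). Terms divisible by $x$ or $y$ can be absorbed into $xy$ by a graded change of coordinates. So a deformation of either local model is formally of the form
\begin{equation}\label{local}
xy=h_P(\zeta)
\end{equation}
for a power series $h_P$ over the base. At a Wahl point we may take $h_P=\zeta+\tau$ with $\tau$ constant.

If $X$ has type B and $h_P=0$ at one point of $\Delta$, then the total space is non-normal along $\Delta$ and $h_P=0$ at all such points. The two components and the double curve then deform, with the same self-intersections. Otherwise the generic fibre is normal, and (\ref{local}) shows that it has T-singularities. In both cases the components are rational, by Castelnuovo's criterion. In the normal case $K^2=9$, so (S3) shows that all zeros of the $h_P$ are simple. Thus the generic fibre is a degenerate plane.

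After a finite extension and a rescaling, any closed point of the generic punctured cone extends to a section. The jets centred on this section with $\ord h\ge m$ form a weighted cone over the base, so their dimension is upper semicontinuous. By Lemma~\ref{arcs} the generic fibre is slc.

The stable locus is therefore open in $H_c$, and $\cN_d$ is its quotient by a product of general linear groups. The assertion for $\cM_d$ follows.
\end{proof}

\begin{thm}\label{smooth}
Degenerate planes have unobstructed deformations over $\bZ$. The stack $\cM_d$ is smooth over $\bZ$, and $V_d$ is dense in each fibre. The locus where $X\not\cong\bP^2$ is a relative normal crossing divisor.
\end{thm}
\begin{proof}
Since $R_m=H^0(\cO_X(m))$ and $H^1(\cO_X(m))=0$, deforming $R$ is equivalent to deforming the sheaf of graded algebras $\bigoplus\cO_X(m)$. Let $\cT^i$ be the degree zero parts of its tangent cohomology sheaves. We have $\cT^2=0$, because $U$ is locally a hypersurface. So the obstructions lie in $H^1(\cT^1)$ and $H^2(\cT^0)$.

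The local models show that $\cT^1$ has length $1$ at each Wahl point. Along $\Delta$ it is the line bundle $\cO_\Delta(\Delta_1|_\Delta+\Delta_2|_\Delta)$, whose dual is locally generated by $x\otimes y$; compare \cite[Lemma~9.2]{Hac}. Its degree is $0$ or $1$ by (\ref{rho}). Hence $H^1(\cT^1)=0$.

Away from a finite set, $\cT^0$ is an extension of the tangent sheaf $T_X$ by $\cO_X$. So it remains to prove $H^2(T_X)=0$.

Suppose $X$ has type A. The dual of $H^2(T_X)$ is the space of sections of $(\Omega^1_X\otimes\omega_X)^{\vee\vee}$. Since $\dim R_1=3$, some member of $|L|$ passes through a given smooth point, and its log canonical threshold is at most $1$. Proposition~\ref{admissible} then gives an admissible pair $(Y,E)$. In a toric chart, a section of $(\Omega^1_X\otimes\omega_X)^{\vee\vee}$ is a combination of logarithmic differentials with coefficients in $\omega_X$. So it pulls back to a section of the sheaf in Proposition~\ref{vanishing}(2), and is zero.

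Suppose $X$ has type B. Extension by zero embeds the sum of the reflexive sheaves $T_{X_i}(-\log\Delta_i)(-\Delta_i)$ in $T_X$, with cokernel supported on $\Delta$. These sheaves have no $H^2$, by Serre duality and Proposition~\ref{vanishing}(2).

So deformations of $R$ are unobstructed, and first order deformations surject onto $H^0(\cT^1)$. The element $F$ lifts to every deformation. Hence $\cM_d$ is smooth over $\bZ$.

For each point $P$ of index greater than $1$, let $\tau_P=h_P(0)$ be the constant term of (\ref{local}) in a versal deformation. A degenerate plane with all indices equal to $1$ is irreducible, as $L^2=1$. It is then smooth with $K^2=9$, so it is $\bP^2$. The boundary is therefore the union of the loci $\tau_P=0$.

By the surjectivity just proved, the $\tau_P$ have nonzero differentials on the tangent space. These are independent unless two of the points lie on $\Delta$ and $\cT^1$ has degree $0$ there. In that case the two points define the same divisor. Indeed, in any family over a discrete valuation ring which smooths $\Delta$, the leading terms of the $h_P$ give a nonzero section of $\cT^1$ on $\Delta$. This section has no zeros, so neither $\tau_P$ vanishes. Thus the boundary is a relative normal crossing divisor. Its complement is dense in each fibre, and so is $V_d$.
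\end{proof}

\begin{cor}\label{markov}
A normal degenerate plane in any characteristic has at most three singular points, and their indices are entries of one solution of $a_1^2+a_2^2+a_3^2=3a_1a_2a_3$.
\end{cor}
\begin{proof}
The locus where all $\tau_P$ vanish is formally smooth over the Witt vectors. So the surface lifts to characteristic zero with the same singularities, and \cite[Corollary~1.2]{HP} applies.
\end{proof}

\section{Uniqueness of stable models}\label{unique}

We introduce models and their weights, and prove that $\cM_d$ is separated. Let $K$ be a field with a nontrivial real valuation $v$, with valuation ring $O$ and residue field $k$. Write $t^s$ for an element of valuation $s$. Fix a form $F\in K[x_0,x_1,x_2]$ of degree $d$, and let $\Omega$ be a nonzero constant multiple of $dx_0\wedge dx_1\wedge dx_2$.

\begin{defn}
A \emph{lattice algebra} is a finitely generated graded $O$-subalgebra $\cR\subset K[x_0,x_1,x_2]$ with $\cR_0=O$ which spans the polynomial ring over $K$. It is a \emph{model} if $R=\cR\otimes k$ is a degenerate plane. For a model, write
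$$F=t^\mu F_\cR,\qquad\Omega=t^\kappa\Omega_\cR,$$
where $F_\cR\in\cR_d$ has nonzero reduction and $\Omega_\cR$ generates $\omega_{\cR/O}$. The \emph{special fibre} is $(X,D)$, with $D$ defined by $F_\cR$. We call the model stable, semistable, or of type A or B according to its special fibre. Its \emph{weight} is
$$a(\cR)=\kappa-c\mu .$$
\end{defn}

Replacing each $\cR_m$ by $t^{sm}\cR_m$ is called \emph{rescaling}. It changes neither the weight nor the family of pairs.

Suppose a lattice algebra has reduced special fibre. The local ring of $\Spec\cR$ at each generic point of that fibre is a valuation ring with the same value group as $K$. We call the resulting valuations $w$ the \emph{valuations of $\cR$}, and use them also to measure differential forms. A function on the generic fibre is integral if and only if each $w$ is nonnegative on it. If $\cR$ is a model and $D$ contains no component of $X$, then $w(F)=\mu$ and $w(\Omega)=\kappa$ for each $w$.

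\begin{thm}\label{separated}
Suppose that $O$ is a complete discrete valuation ring. After a finite extension of $K$, any two stable models differ by a rescaling.
\end{thm}
\begin{proof}
Let $\cR,\cR'$ be stable models, rescaled so that $\mu=\mu'=0$. Let $w'$ be a valuation of $\cR'$. Let $s$ be the minimum of $w'(g)/\deg g$ over homogeneous $g\in\cR$ of positive degree. It is attained on a generator, and after extending $K$ we may assume that $t^s$ exists.

The valuation $w'$ has a centre on the punctured cone of the rescaled model $\bigoplus t^{-sm}\cR_m$. So a smooth neighbourhood in $\Spec\cR'$ of the point defining $w'$ maps to this punctured cone. The rescaled model has generators $t^{-3s}\Omega_\cR$ and $t^{-ds}F$. Proposition~\ref{adjunction} gives
$$\kappa'-\kappa-3s\ \ge\ -\gamma ds\qquad\text{for }\gamma=c\text{ and }\gamma=c+\epsilon .$$
Taking $\gamma=c$ gives $\kappa'\ge\kappa$, so $\kappa'=\kappa$ by symmetry. Taking $\gamma=c+\epsilon$ now gives $s\ge0$. This holds for each $w'$, so $\cR\subset\cR'$. By symmetry $\cR=\cR'$.
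\end{proof}

\section{Modifications of a model}\label{modify}

From now on $K$ is algebraically closed with value group $\bR$, and $F$ defines a smooth curve. We show that extremal models exist, and then describe how to improve a model along an lc place.

\subsection{Extremal models}

\begin{lem}\label{bound}
There is a constant $C$ such that every valuation $w$ of a model satisfies
$$w(\Omega)\ge w(F)-(d-3)m-C,\qquad w(F)\ge dm-C,$$
where $m=\min w(x_i)$. In particular, the weights of models of type A are bounded below.
\end{lem}
\begin{proof}
The second inequality is clear. For any function $g$, the form $dg/g$ is regular at $w$, since a constant multiple of $g$ is a unit there. By smoothness, $F$ and its partial derivatives generate an ideal containing a power of $(x_0,x_1,x_2)$. So either $w(F)\le dm+C$, or, say, $w(\partial F/\partial x_0)\le(d-1)m+C$. In the first case use $w(\Omega)\ge3m-C$. In the second, $\Omega$ is a fixed multiple of $dF\wedge dx_1\wedge dx_2/(\partial F/\partial x_0)$. The first inequality follows after enlarging $C$.

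Finally, rescale so that $m=0$. Then $a(\cR)\ge(1-c)\mu-C\ge-2C$.
\end{proof}

Fix $\gamma>0$ and let $N_0$ be as in Theorem~\ref{bounded}. For a model $\cR$, let $\delta(\cR)$ be the sum over $m\le N_0$ of the valuations of the determinants of bases of $\cR_m$, computed in the monomial basis. It increases when the lattices shrink.

\begin{lem}\label{closed}
The triples $(\kappa,\mu,\delta)$ of the models with $(X,\gamma D)$ slc form a closed subset of $\bR^3$. The same is true if we consider only models of type A.
\end{lem}
\begin{proof}
A model with a choice of bases is an $O$-point of $H_\gamma$, together with an isomorphism of its generic fibre with the polynomial ring which matches $F$ and $\Omega$ up to scalars. Type A corresponds to an open subscheme. Cover the parameter scheme by finitely many affine open sets. The set in question is then a finite union of sets of the form
$$\{\,(v(f_1(z)),v(f_2(z)),v(f_3(z)))\mid z\in Z(K),\ g_1(z),\dots,g_l(z)\in O\,\}.$$
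Here $Z$ is an affine $K$-scheme of finite type, the $g_j$ are regular functions and the $f_i$ are units.

Let $z_n$ be points as in the display with $v(f_i(z_n))\to s_i$. Let $K^*$ be an ultrapower of $K$ along a nonprincipal ultrafilter on the positive integers. It has a valuation with values in the ultrapower of $\bR$. Compose this with the quotient by the convex subgroup of infinitesimals. We obtain an algebraically closed valued extension of $K$. The point $z=(z_n)\in Z(K^*)$ satisfies
$$v(g_j(z))\ge0,\qquad v(f_i(z))=v(t^{s_i}).$$
This is a finite system of conditions with coefficients in $K$. By Robinson's theorem \cite{Ro}, a nontrivially valued algebraically closed field is existentially closed in its valued extensions. So the system has a solution in $Z(K)$.
\end{proof}

\subsection{Modification along a filtration}

Let $\cR$ be a lattice algebra. Consider a decreasing multiplicative filtration of $R$, indexed by $\bZ$ and finite in each degree, with order function $\nu$. Suppose that $\gr R$ is finitely generated. Choose homogeneous $g_i\in\cR$ such that the initial forms of their reductions $\bar g_i$ generate $\gr R$. Put
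$$\cR^\epsilon=O[\,t^{-\epsilon\nu(\bar g_i)}g_i\,],$$
where $t^{\epsilon n}$ means $(t^\epsilon)^n$.

\begin{lem}\label{langton}
For small $\epsilon>0$ the special fibre of $\cR^\epsilon$ is $\gr R$. Given a homogeneous $g\in\cR$ with $\bar g\ne0$, for small $\epsilon$ the element $t^{-\epsilon\nu(\bar g)}g$ lies in $\cR^\epsilon$ and reduces to the initial form of $\bar g$.
\end{lem}
\begin{proof}
The $g_i$ generate $\cR$, by Nakayama's lemma. Choose finitely many bihomogeneous relations defining $\gr R$. One of weight $n$ lifts to a relation in $R$ by adding terms of weight greater than $n$. It then lifts to a relation in $\cR$ by adding terms whose coefficients have positive valuation. Rewrite this in the new generators and divide by $t^{\epsilon n}$. For small $\epsilon$ all the added terms have coefficients of positive valuation. So $\cR^\epsilon\otimes k$ is a quotient of $\gr R$, and the two have the same Hilbert function. The second assertion follows in the same way, by writing $g$ as a polynomial in the $g_i$.
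\end{proof}

\begin{lem}\label{fixed}
Let $U$ be the punctured cone of the special fibre of a lattice algebra, and let $Q\in U$ have stabiliser $\mu_r\subset\bG_m$ with $r>1$. Then $U$ is singular at $Q$. If $U$ is given near $Q$ by one homogeneous equation $f$ in $k[x,y,z,\sigma^{\pm1}]$, then $r$ divides $\deg f$.
\end{lem}
\begin{proof}
The fixed locus of $\mu_r$ on a smooth $O$-scheme is smooth over $O$. So if $U$ were smooth at $Q$, there would be fixed points on the generic fibre. But $\bG_m$ acts freely on the punctured affine space. In the second case the total space is locally cut out of a smooth $O$-scheme by a homogeneous lift of $f$. If $r\nmid\deg f$, this lift vanishes on the whole fixed locus, and we reach the same contradiction.
\end{proof}

\subsection{Modification along an lc place}\label{place}

Let $\cR$ be a model of type A, and suppose that the log canonical threshold $\gamma$ of $D$ on $X$ is at most $c$. Let $(Y,E)$ be given by Proposition~\ref{admissible} for $B=\gamma D$. Choose a Weil divisor $M$ on $Y$, not containing $E$, whose image on $X$ represents $L$. Filter $R_m$ by the order of vanishing $\nu$ along $E$ of its elements, regarded as rational sections of $mM$.

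\begin{prop}\label{degenerate}
The algebra $\gr R$ is finitely generated. For small $\epsilon>0$, the algebra $\cR^\epsilon$ is a model of type A, its special fibre $(X_0,\gamma D_0)$ is lc, and
$$a(\cR^\epsilon)=a(\cR)-\epsilon(c-\gamma)\ord_ED .$$
\end{prop}
\begin{proof}
\emph{Step 1: the graded algebra.} Define $\xi_0$ by requiring $M-\xi_0E$ to be the pullback of $L$. Let $\xi_1$ be the largest number with $M-\xi_1E$ pseudoeffective. For $\xi\in[\xi_0,\xi_1]$ let $P_\xi$ be the nef part of $M-\xi E$. It is either $M-\xi E$ itself or, in case (b) of Definition~\ref{adm}, the pullback of its image on $Y'$.

Choose $u,z\in k(X)$ such that $\ord_Eu=1$ and $z$ restricts to a coordinate on $E$. Use $u$ to define $E|_E$ as a $\bQ$-divisor, and put $\fD(\xi)=P_\xi|_E$. This is a concave piecewise linear function with at most one break. Apply Proposition~\ref{vanishing}(1) and (\ref{restrict}) on $Y$ when $mM-iE$ is nef, and on $Y'$ otherwise. We obtain
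\begin{equation}\label{graded}
\gr R=\bigoplus_{\xi_0m\le i\le\xi_1m}H^0\bigl(E,\lfloor m\fD(i/m)\rfloor\bigr)\,s^mu^i\ \subset\ k(E)[s,u^{\pm1}].
\end{equation}
On each interval of linearity this is a ring of sections of $\bQ$-divisors of nonnegative degree on $\bP^1$. So $\gr R$ is finitely generated. It is cut out by valuations, so it is a normal domain. The surface $X_0=\Proj\gr R$ has function field $k(z,u)$.

\emph{Step 2: the singularities are toric.} The surface $X_0$ is covered by the charts on which a bihomogeneous element $g$ is nonzero. Let $g$ have slope $\xi=i/m$, with $m$ sufficiently divisible, and let $E^\circ\subset E$ be the complement of its zeros. By (\ref{graded}) the chart has coordinate ring
\begin{equation}\label{chart}
\bigoplus_jH^0\bigl(E^\circ,\lfloor\fD'_\xi(j)\rfloor\bigr)\,u^j .
\end{equation}
Here $\fD'_\xi(j)$ is the one-sided derivative of $\fD$ at $\xi$ in the direction $j$. At an endpoint of the interval only one sign of $j$ occurs.

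If $\deg\fD(\xi)>0$ then $E^\circ$ is affine. Near each of its points, (\ref{chart}) is generated by monomials in $u$ and a local parameter, so the singularities are toric. If $\deg\fD(\xi)=0$ then $\xi$ is an endpoint, and (\ref{chart}) is the section ring of $-E|_E$ on $Y$, of $E'|_{E'}$ on $Y'$, or of $E|_E$ when $Y=X$. By admissibility this divisor has at most two nonintegral coefficients, so the ring is toric.

\emph{Step 3: $\gr R$ is a degenerate plane.} By normality and Lemma~\ref{fixed}, the group $\bG_m$ acts freely in codimension $1$ on the punctured cone. So $\gr R$ is the section ring of a Weil divisor class $L$ on $X_0$. A constant multiple of $\Omega$ generates the relative canonical sheaf of $\Spec\cR^\epsilon$ on the generic fibre and at the generic point of the special fibre. It therefore generates on the whole smooth locus. Hence $K_{X_0}\sim-3L$ and $K_{X_0}^2=9$.

Let $L$ have index $r$ at a point $P$. Form the cyclic cover of degree $r$ using a monomial trivialisation of $rL$. It is toric and Gorenstein, so it has the form $xy=z^e$. Thus $\bigoplus\cO_{X_0}(m)$ is locally defined by a homogeneous equation $xy=z^e\sigma^j$ with $\deg\sigma=r$. The degrees of $x$ and $y$ are prime to $r$, by freeness in codimension $1$. By Lemma~\ref{fixed},
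$$\deg x+\deg y\equiv e\deg z\equiv0\pmod r .$$
The index of $K_{X_0}$ at $P$ is $r'=r/(r,\deg z)$, which divides both $r$ and $e$. The local class group has order $er$. So $P$ is a T-singularity, and it contributes $er/r'^2-1$ to the sum in (S3). Since $K_{X_0}^2=9$, every contribution is zero. Hence $e=r=r'$, which gives Definition~\ref{plane}(2).

\emph{Step 4: the weight and the threshold.} Let $G\in\cR_m$ have nonzero reduction, and put $B=\frac3m(\bar G=0)$. Let $\eta$ be the contraction of $\Omega_\cR$ with the Euler vector field. Lift $u$ and $z$ to rational functions on $\bP^2_K$ and write
$$\eta^m/G^3=\psi\cdot\Bigl(\frac{du}u\wedge dz\Bigr)^m .$$
The function $\psi$ has a nonzero reduction $\bar\psi$, and $n=\ord_E\bar\psi$ is $m$ times the log discrepancy of $E$ for $(X,B)$. Apply Lemma~\ref{langton} to numerators and denominators. For small $\epsilon$, the functions $t^{-\epsilon}u$ and $z$ reduce to the coordinates $u,z$ on $X_0$, and $t^{-\epsilon n}\psi$ reduces to the leading term of $\bar\psi$.

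For $G=F_\cR$ this shows that the weight changes by $\epsilon n/d$. The log discrepancy of $E$ for $(X,cD)$ is $(\gamma-c)\ord_ED$, so the formula follows.

Next choose $G$ so that $B=\gamma D+H$. Here $H=0$ if $\gamma=c$, and otherwise $H$ is a small multiple of a general very ample divisor of large degree. Then $E$ is an lc place of $(X,B)$, so $n=0$, and $(E,\Diff_E B_Y)$ is lc, where $B_Y$ omits $E$. The reduction of $\eta^m/G^3$ on $X_0$ is
\begin{equation}\label{form}
\bar\psi|_E\cdot\Bigl(\frac{du}u\wedge dz\Bigr)^m .
\end{equation}
So the limit $(X_0,B_0)$ is crepant birational to the product of $(E,\Diff_EB_Y)$ and $(\bP^1,0+\infty)$. It is therefore lc, and $B_0\ge\gamma D_0$.
\end{proof}

\section{Existence of stable models}\label{exist}

We first minimise the weight to obtain a semistable model. We then make the lattice as small as possible.

\begin{thm}\label{semistable}
There is a semistable model of type A.
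\end{thm}
\begin{proof}
Choose a rational $\gamma_0>0$ such that the special fibre of $O[x_0,x_1,x_2]$ is lc with coefficient $\gamma_0$. By Lemmas~\ref{bound} and~\ref{closed}, there is a model of least weight among the models of type A with $(X,\gamma_0D)$ lc. If its threshold were less than $c$, Proposition~\ref{degenerate} would give another such model of smaller weight.
\end{proof}

\begin{thm}\label{stable}
There is a stable model.
\end{thm}
\begin{proof}
Multiply $F$ and $\Omega$ by constants so that $\kappa=\mu=0$ for the model of Theorem~\ref{semistable}. Consider all semistable models, of either type, with $\kappa=\mu=0$. By Lemma~\ref{bound} they all contain $t^{C}x_0,t^{C}x_1,t^{C}x_2$ for a fixed $C$. So $\delta$ is bounded above. By Lemma~\ref{closed} there is such a model $\cR$ with $\delta$ maximal.

Suppose that $\cR$ is not stable. We will construct a nontrivial filtration of $R$ with all orders nonpositive, such that the modified algebra is again a semistable model with $\kappa=\mu=0$. Some generator of $R$ then has negative order. By Lemma~\ref{langton} the modification increases $\delta$, a contradiction.

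\medskip
\emph{Case 1: $X$ has type A.} The threshold of $D$ is $c$. We use the notation of Section~\ref{place}. The divisor $E$ is exceptional, and $d(K_Y+E)+3D_Y\sim0$, where $D_Y$ is the strict transform. Choose $M\sim\alpha D_Y-\beta(K_Y+E)$. Then
$$3M\sim-(K_Y+E),\qquad dM\sim D_Y .$$
Hence $\nu(\bar F)=0$, and $\cR^\epsilon$ has $\kappa=\mu=0$ by Proposition~\ref{degenerate}. Since $M\cdot E>0$ and $M$ is big, we have $\xi_0<0<\xi_1$.

Let $\cR'$ be the modification of $\cR$ for the filtration with order function $\min(\nu,0)$, using the same small $\epsilon$. Its special fibre is the finitely generated algebra
$$R'=R^+\times_{\gr_0R}\gr_{\le0}R,\qquad R^+=\bigoplus_mH^0(Y,mM).$$
The inclusions $\cR'\subset\cR$ and $\cR'\subset\cR^\epsilon$ induce the two projections. So the valuations of $\cR'$ are those of $\cR$ and $\cR^\epsilon$, and both vanish on $F$ and $\Omega$. We check that $R'$ is a degenerate plane of type B.

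The surface $X_1=\Proj R^+$ is $Y$ if $M$ is ample, and $Y'$ otherwise. The curve $\Delta=\Proj\gr_0R$ is $E$ or $E'$. So $(X_1,\Delta)$ is plt, with at most two singular points on $\Delta$, and $K_{X_1}+\Delta\sim-3L$.

The surface $X_2=\Proj\gr_{\le0}R$ is normal, and $X_2\setminus\Delta$ is an open subset of $X_0$. Along $\Delta$ it has the charts (\ref{chart}) with $\xi=0$ and $j\le0$. So $(X_2,\Delta)$ is toric and plt there. The ring $\gr_0R$ is nonzero in all large degrees, so $\cO(1)$ is invertible at the generic point of $\Delta$. The form (\ref{form}) has a logarithmic pole along $\Delta$, and $F$ does not vanish on $\Delta$. Hence $K_{X_2}+\Delta\sim-3L$ too.

It follows from (S1) that $L$ generates the local class group of each $X_j$ at each point of $\Delta$. So $\bigoplus\cO_{X_j}(m)$ is locally $k[x_j,z,\sigma^{\pm1}]$, with $\Delta$ given by $x_j=0$ and with $\deg x_j,\deg z$ prime to $r=\deg\sigma$. The quotients by $x_1$ and $x_2$ agree. So $r$ is the same on both sides, and we may choose $z$ and $\sigma$ compatibly. The fibre product is $k[x_1,x_2,z,\sigma^{\pm1}]/(x_1x_2)$, and $r$ divides $\deg x_1x_2$ by Lemma~\ref{fixed}. This gives Definition~\ref{plane}(2).

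The punctured cone of $\cR'$ is now locally a hypersurface over $O$. The form $\Omega$ generates its relative dualising sheaf on the generic fibre and at both generic points of the special fibre, hence everywhere. Together with the fibre product description, this gives Definition~\ref{plane}(1). Finally, $-\Delta_1^2$ and $\Delta_2^2$ are the right and left derivatives of $\deg\fD$ at $0$. By concavity $\Delta_1^2+\Delta_2^2\ge0$.

The two components, with boundary $\Delta+cD$, are crepant birational to $(X,cD)$ and $(X_0,cD_0)$. Both are lc, so $\cR'$ is semistable. The filtration is nontrivial because $\xi_0<0$.

\medskip
\emph{Case 2: $X$ has type B.} Since $X$ is not stable, one component, say $(X_1,\Delta+cD_1)$, has an lc place $E\ne\Delta$. By Lemma~\ref{prime} its centre is a point not on $\Delta$. Let $Z\to X_1$ extract $E$, and let $\Theta$ be the strict transform of $cD_1$. Then $K_Z+\Delta+E+\Theta\equiv0$. By Lemmas~\ref{extract} and~\ref{prime}, the differents on $\Delta$ and $E$ have coefficients less than $1$.

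Run the minimal model program for $K_Z+\Theta\equiv-(\Delta+E)$. Each step is crepant for the full pair and preserves the differents. So $\Delta$ and $E$ remain disjoint. Neither is contracted, since $\Delta+E$ is positive on the contracted curves. The program ends with a Mori fibre space containing two disjoint curves. It is therefore a $\bP^1$-fibration with irreducible fibres. One of $\Delta,E$ is horizontal, and then so is the other, by disjointness. Intersecting $K_Z+\Delta+E+\Theta$ with a fibre shows that both are sections and that $\Theta$ is vertical.

Write $k(X_1)=k(\Delta)(u)$, where $u$ has its zero on $\Delta$ and its pole on $E$. The $d$-canonical form defining the pair is the product of a form on $\Delta$ and $(du/u)^d$. So $(X_1,\Delta+cD_1)$ is crepant birational to the product of $(\Delta,\Diff)$ and $(\bP^1,0+\infty)$.

Let $C$ be a vertical prime divisor on $X_1$. It lies over a point of $\Delta$ with local parameter $z$, where the different has coefficient $b<1$. The log discrepancy of $C$ is at most $1$. It equals
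$$A+(1-b)\ord_Cz,$$
where $A$ is the log discrepancy for the full toric boundary in $z,u$. Since $A$ is a nonnegative integer and the second term is positive, $A=0$. So $\ord_C$ is a monomial valuation in $z$ and $u$.

The class $L|_{X_1}\sim\alpha D_1-\beta(K_{X_1}+\Delta)$ is represented by a vertical divisor. Thus $H^0(X_1,mL)$ is the subspace of $k(\Delta)[u]$ cut out by inequalities for monomial valuations. It is therefore graded by the degree in $u$. Elements of positive degree vanish on $\Delta$. So the grading extends to a nontrivial grading of $R$ which is trivial on $X_2$. The element $\bar F$ has degree $0$, since $D_1$ is vertical.

Take the filtration with order function minus the degree in $u$. Its associated graded algebra is $R$, with the same $\bar F$. So the modified algebra is a semistable model. The valuation belonging to $X_2$ is unchanged, and hence $\kappa=\mu=0$.
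\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{reduction}]
In view of Proposition~\ref{hilbert}, Theorem~\ref{smooth} and Remark~\ref{compare}, it remains to prove properness. The stack $\cM_d$ is of finite type over $\bZ$ and $V_d$ is a dense open substack. So the valuative criteria need only be tested on discrete valuation rings whose generic point maps to $V_d$, and we may pass to extensions of valuation rings.

Theorem~\ref{separated} shows that $\cM_d$ is separated, since rescalings become trivial in $\cM_d$. The diagonal is then proper and affine, hence finite. Every discretely valued field embeds in an algebraically closed field with value group $\bR$. So Theorem~\ref{stable} gives the existence part of the criterion, and $\cM_d$ is proper.

Finally, $\cM_d$ admits a finite surjection from a scheme \cite[Theorem~2.7]{EHKV}. This scheme is proper over $\bZ$, so a finite extension suffices in Theorem~\ref{reduction}.
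\end{proof}

\section{An example and a complement}\label{examples}

We show that Theorem~\ref{main} cannot be stated with Deligne--Mumford stacks, and record what the method gives in the remaining degrees.

\begin{ex}\label{two}
Let $k$ have characteristic $2$. Let $X=\bP(1,1,4)$ with $L=\cO(2)$, and let $D$ be the curve $z^2=x^7y+xy^7$. It misses the vertex. The derivative of $x^7+x$ is $(x^3+1)^2$, so the singularities of $D$ are three ordinary cusps. Their threshold is $5/6>3/4$. Thus $(X,D)$ is a stable pair of degree $4$. It is preserved by $z\mapsto z+g(x,y)$ for every binary quartic $g$ with $g^2=0$. So its automorphism group scheme contains $\alpha_2^{\,5}$, and $\cM_4$ is neither Deligne--Mumford nor tame at $2$.
\end{ex}

\begin{prop}\label{three}
Let $K$ be algebraically closed with value group $\bR$. Let $F$ define a smooth plane curve over $K$ of any degree $d\ge4$, possibly divisible by $3$. Then there is a model of type A whose special fibre $(X,\frac3dD)$ is lc.
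\end{prop}
\begin{proof}
For $n\ge2$ the form $F^nx_0$ has degree $nd+1$. We may assume that $3\mid d$, so this degree is prime to $3$. The proof of Theorem~\ref{semistable} used smoothness only to bound the weight below. Rescale a model so that $\min w(x_i)=0$. Then $w(\Omega)$ is bounded below, up to a constant, by each of $w(F)$, $w(x_0)$ and $0$, as in Lemma~\ref{bound}. Since $3(n+1)\le nd+1$, the weight for $F^nx_0$ is bounded below.

We obtain models of type A on which $D$ has threshold at least $3n/(nd+1)$. These numbers tend to $3/d$. Log canonical thresholds of Weil divisors on surfaces satisfy the ascending chain condition in every characteristic \cite{Al}. So one of the thresholds is at least $3/d$.
\end{proof}

\begin{thebibliography}{EHKV}

\bibitem[Al]{Al} V. Alexeev, Two two-dimensional terminations, Duke Math. J. 69 (1993).

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, Existence of moduli spaces for algebraic stacks, Invent. Math. 234 (2023).

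\bibitem[ABP]{ABP} E. Arvidsson, F. Bernasconi, Zs. Patakfalvi, On the properness of the moduli space of stable surfaces over $\bZ[1/30]$, Moduli 1 (2024), e3.

\bibitem[AB+]{AB} K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu, X. Wang, Moduli of boundary polarized Calabi--Yau pairs, arXiv:2307.06522.

\bibitem[ADL]{ADL} K. Ascher, K. DeVleming, Y. Liu, Wall crossing for K-moduli spaces of plane curves, Proc. London Math. Soc. 128 (2024).

\bibitem[BM+]{BM} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, Publ. Math. IH\'ES 138 (2023).

\bibitem[CTW]{CTW} P. Cascini, H. Tanaka, J. Witaszek, On log del Pezzo surfaces in large characteristic, Compos. Math. 153 (2017).

\bibitem[EHKV]{EHKV} D. Edidin, B. Hassett, A. Kresch, A. Vistoli, Brauer groups and quotient stacks, Amer. J. Math. 123 (2001).

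\bibitem[EMY]{EMY} L. Ein, M. Musta\c{t}\u{a}, T. Yasuda, Jet schemes, log discrepancies and inversion of adjunction, Invent. Math. 153 (2003).

\bibitem[El]{El} N. Elkies, The Klein quartic in number theory, in \emph{The eightfold way}, MSRI Publ. 35, 1999.

\bibitem[Fu]{Fu} T. Fujita, Vanishing theorems for semipositive line bundles, in Lecture Notes in Math. 1016, 1983.

\bibitem[Hac]{Hac} P. Hacking, Compact moduli of plane curves, Duke Math. J. 124 (2004). Numbering as in the arXiv version.

\bibitem[HP]{HP} P. Hacking, Y. Prokhorov, Smoothable del Pezzo surfaces with quotient singularities, Compos. Math. 146 (2010).

\bibitem[HS]{HS} M. Haiman, B. Sturmfels, Multigraded Hilbert schemes, J. Algebraic Geom. 13 (2004).

\bibitem[Har]{Har} B. Harbourne, Anticanonical rational surfaces, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[IR]{IR} S. Ishii, A. Reguera, Singularities in arbitrary characteristic via jet schemes, in \emph{Hodge theory and $L^2$-analysis}, 2017; arXiv:1510.05210.

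\bibitem[Ko1]{Ko1} J. Koll\'ar, Polynomials with integral coefficients, equivalent to a given polynomial, Electron. Res. Announc. Amer. Math. Soc. 3 (1997).

\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).

\bibitem[LN]{LN} Y. Lee, N. Nakayama, Simply connected surfaces of general type in positive characteristic via deformation theory, Proc. London Math. Soc. 106 (2013).

\bibitem[Ma]{Ma} M. Manetti, Normal degenerations of the complex projective plane, J. Reine Angew. Math. 419 (1991).

\bibitem[MN]{MN} M. Musta\c{t}\u{a}, J. Nicaise, Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton, Algebr. Geom. 2 (2015).

\bibitem[Pe]{Pe} J. Peng, $\bG_m$-equivariant degenerations of del Pezzo surfaces, arXiv:2503.06612.

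\bibitem[Ro]{Ro} A. Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[SSW]{SSW} M. Schwegele, K. Stern, S. Wewers, Semistable reduction of smooth quartics, arXiv:2606.13863.

\bibitem[Se]{Se} J. Sebag, Int\'egration motivique sur les sch\'emas formels, Bull. Soc. Math. France 132 (2004).

\bibitem[SW]{SW} K. Stern, S. Wewers, Models of hypersurfaces and Bruhat--Tits buildings, arXiv:2501.02638.

\bibitem[Ta]{Ta} H. Tanaka, Minimal model program for excellent surfaces, Ann. Inst. Fourier 68 (2018).

\end{thebibliography}

\end{document}
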